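\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\mov}{\mathsf{mov}}
\newcommand{\PC}{\mathsf{PC}}
\newcommand{\PageD}{\textsf{PageD}}
\newcommand{\SD}{\textsf{ServerD}}
\newcommand{\STW}{\textsf{ServerTW}}
\newcommand{\STWP}{\textsf{ServerTWPenalties}}

\title{Time Windows and Delays: From Caching to Arbitrary Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weighted paging with delay is the $k$-server problem with delay on a star. Gupta, Kumar and Panigrahi gave an $O(\log k\log n)$-competitive algorithm for it, and two recent papers reach the optimal $O(\log k)$. We show that $O(\log k)$ is achievable on every weighted tree of bounded depth. Against an optimum with $k'\le k$ servers, the ratio on these trees falls to the optimal $O(\log\frac{2k}{k-k'+1})$.

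On arbitrary $n$-point metrics we obtain the ratio $O(\log^2k\log n)$. The previous bounds were $O(k\log^5n)$ for delays, and a polylogarithm of $n$ and the aspect ratio for time windows. We also prove that the dependence on $n$ cannot be removed: every randomized algorithm has ratio $\Omega(\sqrt{\log n})$, already for one server with time windows on a planar graph. This answers the main open question of Azar, Ganesh, Ge and Panigrahi (STOC '17) in the negative.
\end{abstract}

\section{Introduction}

A cache that may postpone a request can often serve it together with others. Gupta, Kumar and Panigrahi~\cite{GKP20} studied this tradeoff in \emph{weighted paging with delay} (\PageD), and gave an $O(\log k\log n)$-competitive algorithm for $n$ pages and a cache of size $k$. Born, Disser and Thelen~\cite{BDT26} and Naor and Tsachor~\cite{NT26} recently improved the ratio to $O(\log k)$. Delay thus costs only a constant factor on a star. We ask how far this extends.

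In the \emph{$k$-server problem with delay} (\SD), $k$ servers move in an $n$-point metric $(M,d)$. A request $(x,a,F)$ is revealed in step $a$. It consists of a point $x$ and a non-decreasing loss function $F:\{a,a+1,\dots\}\to[0,\infty]$ with finitely many values. In each step the algorithm sees the new requests and then makes any finite sequence of moves. It pays the distance moved. For each request it also pays $F(t)$, where $t\ge a$ is the first step during which a server is at $x$ (or $\max F$ if there is none). Losses with values $0$ and $\infty$ give the problem with \emph{time windows} (\STW). Up to an additive constant, \PageD{} is \SD{} on a star whose edges have half the page weights as lengths.

An algorithm is $c$-competitive if its expected cost on every fixed input is at most $c\cdot\opt+b$, where $b$ does not depend on the requests. We write $\log k$ for $\log(k+1)$.

\begin{theorem}[Main Results: Trees]\label{thm:trees}
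On every weighted tree of depth $h$, \SD{} has a randomized $O(h^2\log k)$-competitive algorithm. For every $1\le k'\le k$, it also has one with ratio $O(h^3\log\frac{2k}{k-k'+1})$ against the optimum with $k'$ servers. In particular, \PageD{} has ratio $O(\log\frac{2k}{k-k'+1})$ against a cache of size $k'$.
\end{theorem}

For fixed $h$ both bounds are optimal, even without delay~\cite{BCR23,You91}. The case $h=1$, $k'=k$ is the result of~\cite{BDT26,NT26}. To our knowledge, the bound for $k'<k$ is new even for \PageD.

\begin{theorem}[Main Results: General Metrics]\label{thm:general}
On every $n$-point metric, \SD{} has a randomized $O(\log^2k\log n)$-competitive algorithm. On ultrametrics the ratio is $O(\log^2k+\log n)$.
\end{theorem}

The previous bound for \SD{} was $O(k\log^5n)$, due to Azar et al.~\cite{AGGP17}, who asked for a logarithmic dependence on $k$. For \STW, a ratio of $\mathrm{poly}\log(n\Delta)$ was known, where $\Delta$ is the aspect ratio~\cite{GKP21}.

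Without delay, the ratio $O(\log^2k)$ is achievable on every metric~\cite{OAI26}. One would therefore like to prove that delay costs a constant factor on every metric. For $k=1$, this is the main open question of~\cite{AGGP17}. We show that it is false.

\begin{theorem}[Main Results: Lower Bound]\label{thm:lower}
For all $k\ge1$ and $L\ge2$ there is a weighted planar graph with $k+O(4^L)$ vertices on which every randomized algorithm for \STW{} has ratio $\Omega(\sqrt L)$. Hence the worst-case ratio on $n\ge2k$ points is $\Omega(\sqrt{\log n})$.
\end{theorem}

Together with~\cite{BCR23}, this places the worst-case ratio of \SD{} for $n\ge 2k$ between $\Omega(\log^2k+\sqrt{\log n})$ and $O(\log^2k\log n)$. We do not close this gap. Our algorithms use the minimax theorem, and we do not claim that they run in polynomial time.

The first bound of Theorem~\ref{thm:trees} and Theorem~\ref{thm:general} use a tree allocation result from the preprint~\cite{OAI26}, stated as Lemma~\ref{lem:oai}. Without it, our proofs give these bounds with an extra factor of $h$ and $\log n$ respectively. The second bound of Theorem~\ref{thm:trees} and Theorem~\ref{thm:lower} do not depend on it.

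\subsection{Our Techniques}

Like~\cite{GKP20}, we solve a relaxation online and then convert its solution into a schedule. Our relaxation decides where the servers rest between steps, and the conversion adds round trips. Naor and Tsachor~\cite{NT26} make a similar separation for paging.

\paragraph{The Occupancy Relaxation.}
When a request expires, we spread its penalty over the clusters that contain it, smallest first. A cluster accepts only as much as it would cost to enter it once during the request's window. This gives a problem without windows, in which a solution pays the charges placed on clusters that hold no server. We solve it by tracking the posterior distribution of the optimum, a method taken from~\cite{OAI26}.

\paragraph{Converting the Solution to a Schedule.}
On trees we invest in counters on the edges, following Azar and Touitou~\cite{AT19}. A short flow argument bounds the investments by the cost of the relaxation. On general metrics, doing this on a random tree would lose $\log n$ twice. We instead use the tree only to decide when and where to serve, and buy Steiner forests in the original metric, with the doubling and certification scheme of~\cite{AT20,Tou23}. The new point is that the cost of the relaxation is charged only $O(\log k)$ times, because it is needed only to reach the $k$ starting positions of the optimal servers.

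\paragraph{The Lower Bound.}
We attach short pendant edges to the diamond graph of Imase and Waxman~\cite{IW91}. Serving a pendant request early is cheap, but usually wasted because the request is released again. Waiting risks an extra traversal of the graph. The lower bound for set cover with delay~\cite{ACKT20} exploits the same dilemma. In the diamond graph it can be posed at all $L$ scales at once, while a single walk of the optimum passes through all of them.

\subsection{Related Work}

Weighted paging without delay has ratio $\Theta(\log k)$~\cite{BBN12}. Polylogarithmic bounds for $k$-server were obtained in~\cite{BBMN15,BCLLM18}, and the worst-case order is $\Theta(\log^2k)$~\cite{BCR23,OAI26}. With delay, Azar et al.~\cite{AGGP17} gave a deterministic $O(kh^4)$ bound on hierarchically separated trees of depth $h$. Touitou~\cite{Tou23} gave a deterministic $O(\log n)$ bound for one server on any metric. Multi-level aggregation with delay, where one server always returns to the root of a tree, has ratio linear in the depth~\cite{ACKPZ26}. Azar and Touitou~\cite{AT20} proved $\Omega(\sqrt{\log n})$ lower bounds for node-weighted and directed Steiner tree with deadlines, and left the edge-weighted undirected case open. Our construction applies to that case too.

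\paragraph{Paper Outline.}
Section~\ref{sec:relax} defines the relaxation, Section~\ref{sec:convert} converts its solutions into schedules, and Section~\ref{sec:solve} solves it. Section~\ref{sec:delay} passes from penalties to delays and proves Theorems~\ref{thm:trees} and~\ref{thm:general}. Theorem~\ref{thm:lower} is proved in Appendix~\ref{sec:lower}, and a rounding lemma in Appendix~\ref{sec:round}.

\section{The Occupancy Relaxation for \STWP}\label{sec:relax}

Until Section~\ref{sec:delay} we work with the problem \STWP. A request $q$ has a point $x_q$, a window $I_q=[a_q,e_q]$ of steps, and a penalty $\pi_q\in(0,\infty]$. It is revealed in step $a_q$. Its penalty is paid unless a server is at $x_q$ at some moment during $I_q$. We write $\pi(Q)=\sum_{q\in Q}\pi_q$. Fix an optimal solution with $k'\le k$ servers, of cost $\opt$. Initial positions affect only the additive constant, so we fix them arbitrarily.

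\paragraph{HSTs.}
Fix a constant $\tau\ge2$ that is large enough for Lemma~\ref{lem:oai}. An \emph{HST} is a rooted tree $T$ whose leaves are the points of $M$, all at the same depth. Each node $v$ has an integer level, one less than that of its parent $v^+$. The edge above $v$ has length $w_v=\tau^{\mathrm{level}(v)}$. We require the tree metric $d_T$ to satisfy $d\le d_T$. A node is identified with the set of points below it, whose diameter is less than $2w_v$. Every node counts as being above and below itself. Let $\opt_T$ be the cost of the fixed optimal solution when its moves are measured in $d_T$.

Suppose that each internal node marks one child as its \emph{spine child}. Call all other non-root nodes \emph{heads}, and let $H(v)$ be the number of heads above $v$. We say that $T$ has \emph{spine depth} $h\ge1$ if $H(v)\le h$ for all $v$.

\paragraph{The Relaxation.}
A \emph{placement} is a vector $N$ of non-negative integers on the nodes, with $N_{\rm root}=k$ and $N_v\ge\sum_{c:\,c^+=v}N_c$. A node is \emph{occupied} if $N_v>0$, and \emph{empty} otherwise. In the \emph{occupancy problem}, step $t$ reveals finite charges $\gamma_v(t)\ge0$, and then a placement $N(t)$ is chosen. The cost at a non-root node $v$ during a set $J$ of steps is
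\[
V_v(J)=\sum_{t\in J}\Big(w_v\,|N_v(t)-N_v(t-1)|+\gamma_v(t)\,\one[N_v(t)=0]\Big).
\]
The total cost over all nodes and steps is denoted $V$. A \emph{leaf placement} puts $k'$ servers on the leaves and records the number below each node. Its cost is defined by the same formula.

The requests generate charges as follows. In step $t$, process all requests with deadline $t$, served or not, in a fixed order. For request $q$, go through the non-root nodes $v$ above $x_q$ from the bottom up, and add to $\gamma_v(t)$ the amount
\[
\pi_{q,v}=\min\big\{\text{the part of $\pi_q$ not yet assigned},\ (w_v-\text{the charge on $v$ so far during }I_q)_+\big\}.
\]
The charges depend only on the input and on $T$.

\begin{claim}\label{cl:valid}
Let $X(t)$ be the leaf placement of the optimal solution at the end of step $t$. Its occupancy cost is at most $2\,\opt_T$.
\end{claim}
\begin{proof}
The movement of $X$ and the charges of requests that the optimum does not serve total at most $\opt_T$. If it serves $q$ and $X_v(e_q)=0$ for some $v$ above $x_q$, then a server leaves $v$ in some step $s\in I_q$. So it suffices to show that $\sum_{q:\,s\in I_q}\pi_{q,v}\le w_v$ for all $v$ and $s$. Let $q^*$ be the last request processed that has a positive term in this sum. All other terms were placed during $[s,e_{q^*}]\subseteq I_{q^*}$, so the definition of $\pi_{q^*,v}$ gives the bound.
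\end{proof}

Given placements $N(t)$, call $q$ \emph{covered} if $\sum_v\pi_{q,v}\one[N_v(e_q)=0]=\pi_q$. The penalties of covered requests total at most $V$.

\begin{claim}\label{cl:dich}
If $q$ is uncovered and a node $v$ above $x_q$ is empty in some step of $I_q$, then $V_v(I_q)\ge w_v$.
\end{claim}
\begin{proof}
This is clear if $N_v$ changes during $I_q$. Otherwise $v$ and its descendants are empty throughout $I_q$. As $q$ is uncovered, its penalty was not used up at or below $v$. Hence the charge on $v$ during $I_q$ reached $w_v$, and all of it is paid.
\end{proof}

\section{Solving \STWP{} Online using Online Solutions to the Relaxation}\label{sec:convert}

\begin{theorem}\label{thm:convert}
Suppose placements $N(t)$ of total cost $V$ are given online. There are deterministic online algorithms for \STWP{} with cost
\begin{itemize}
\item[(a)] $O(h)\cdot V$, if $T$ has spine depth $h$;
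\item[(b)] $O(\log k)\cdot V+O(\opt_T)+O(\log n)\cdot\opt$, for any $T$.
\end{itemize}
\end{theorem}

Choose a representative point in each node. Both algorithms begin step $t$ by moving so that $N_v(t)-\sum_{c:\,c^+=v}N_c(t)$ servers are assigned to the representative of $v$. The representatives of $v$ and $v^+$ are within distance $2\tau w_v$, so these moves cost $O(V)$. Let $S_t$ be the resulting set of positions. Every occupied node contains a point of $S_t$, and requests at occupied leaves are served at once. All further moves are round trips from $S_t$.

\subsection{The Online Algorithm for Small Spine Depth}

Each request has a residual $r_q$, initially $\pi_q$. Each non-root node has a counter $z_v$, initially $0$. In step $t$, a node is \emph{open} if it is occupied or has been opened during this step. Requests at open leaves count as served. A request is \emph{live} if it is released and unserved, $e_q\ge t$, and $r_q>0$. There are two procedures.
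\begin{itemize}
\item \textsc{Pour}$(q,B)$. Let $v$ be the highest node above $x_q$ that is not open. Move the amount $\min\{B,r_q,w_v-z_v\}$ from $r_q$ to $z_v$. If now $z_v=w_v$, reset $z_v$ to $0$ and call \textsc{Open}$(v)$.
\item \textsc{Open}$(v)$. Open $v$, its spine child, that node's spine child, and so on down to a leaf. Take a budget of $w_v$. While the budget is positive and some live request lies below $v$, pick such a request $q$ with the earliest deadline. Call \textsc{Pour}$(q,B)$ with $B$ the remaining budget, and deduct the amount that this pour moves from $r_q$.
\end{itemize}
In step $t$, while some live request $q$ has deadline $t$, the algorithm makes the \emph{forced} pour \textsc{Pour}$(q,\infty)$. Every pour exhausts a budget, exhausts a residual, or opens a node, so this ends. The opened nodes form subtrees hanging from occupied nodes. Each subtree is then toured by a server from the node it hangs from.

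\subsubsection{The Cost Guarantee}

Let $P$ be the total amount poured, and $P_0$ the total amount of the forced pours.

\begin{claim}\label{cl:hops}
The algorithm pays $O(V+P)$, and $P\le(h+1)P_0$.
\end{claim}
\begin{proof}
A call \textsc{Open}$(v)$ opens nodes of total weight at most $2w_v$, and it follows pours of total $w_v$ into $v$. So the tours cost $O(P)$. A request that expires unserved has poured its whole penalty, so the penalties total at most $P$.

Let $Q_i$ be the amount poured into nodes $v$ with $H(v)=i$. The budgets of the calls at these nodes total at most $Q_i$. A call at $v$ pours only into heads strictly below $v$, because every opened node has an open spine child. Hence $\sum_{j\le i}Q_j\le P_0+\sum_{j<i}Q_j$. Thus $Q_i\le P_0$ for $i=0,\dots,h$.
\end{proof}

To bound $P_0$, we define sets of steps in hindsight. For a non-root node $v$, scan the steps in order, and declare a \emph{tick} whenever the cost at $v$ since the previous tick reaches $w_v$. Let $K_v$ be the set of ticks. Then $\sum_vw_v|K_v|\le V$, and every interval $J$ with $V_v(J)\ge w_v$ contains a tick.

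Let $A_{\rm root}$ be the set of all steps, and proceed downwards. The set $A'_v$ contains, for each $s\in K_v$, the last element of $A_{v^+}$ that is at most $s$ and the first that is at least $s$, when they exist. Put $A_v=A'_v\cup\{s:N_v(s)>0\}$. Then $|A_v'|\le2|K_v|$ and $A_v\subseteq A_{v^+}$.

\begin{claim}\label{cl:avail}
If $q$ is uncovered, then $I_q$ meets $A_v$ for every $v$ above $x_q$.
\end{claim}
\begin{proof}
We use induction from the root. If $v$ is occupied in some step of $I_q$, we are done. Otherwise $I_q$ contains a tick $s$, by Claim~\ref{cl:dich}. It also contains an element of $A_{v^+}$, and hence the nearest one on that side of $s$.
\end{proof}

\begin{lemma}\label{lem:flow}
$P_0\le4V$.
\end{lemma}
\begin{proof}
Call a pour of $q$ into $v$ in step $t$ \emph{good} if $A_v\cap(t,e_q]=\varnothing$. Forced pours are good. Let $G$ be the total amount of the good pours.

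The resets of $z_v$ divide the pours into $v$ into \emph{cycles}, each of total at most $w_v$. Consider a cycle that contains a good pour of an uncovered request $q$, made in step $t$. Let $t_0<t$ be the step of the call \textsc{Open}$(v)$ preceding the cycle, with $t_0=0$ for the first cycle. There are two cases.

\emph{Case 1: $A_v$ meets $(t_0,t]$.} Then $(t_0,t]$ meets $A'_v\cup K_v$. Indeed, $v$ is empty in step $t$, so if it was occupied earlier in this interval, the change is a tick. These intervals are disjoint for different cycles of $v$. So $v$ has at most $3|K_v|$ such cycles.

\emph{Case 2: $A_v$ misses $(t_0,t]$.} Then it misses $(t_0,e_q]$, so $a_q\le t_0$ by Claim~\ref{cl:avail}. Thus $q$ was live throughout the call \textsc{Open}$(v)$ in step $t_0$. That call therefore spent its whole budget $w_v$ on requests with deadlines at most $e_q$. It poured into nodes $c$ with $A_c\subseteq A_v$, so these pours were good.

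Let $W$ be the sum of $w_v$ over all cycles in Case 2. Different cycles follow different calls, so $G\ge P_0+W$. On the other hand, covered requests pour at most $V$, and the cycles in Case 1 total at most $3V$. So $G\le4V+W$.
\end{proof}

Claim~\ref{cl:hops} and Lemma~\ref{lem:flow} prove Theorem~\ref{thm:convert}(a).

\subsection{The Online Algorithm for the General Setting}

Extend $T$ above its root by an infinite path of nodes that are always occupied. For a set $R$ of requests, let $\PC_t(R)$ be the least cost of connecting the points of some $R'\subseteq R$ to $S_t$ by a forest in $(M,d)$, plus $\pi(R\setminus R')$. Such a solution can be \emph{executed} at cost at most $2\PC_t(R)$, by touring the forest and abandoning $R\setminus R'$.

A request is now \emph{live} from its release until it is served or abandoned. It may have a \emph{pointer} to a node above it, and a \emph{witness}. Initially it has neither. Each node has a counter $z_v$, initially $0$. Put $\kappa=4\tau+2$. The following procedure is called only when $v^+$ is occupied.
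\begin{itemize}
\item \textsc{Service}$(v)$. List by deadline the live requests below $v$ that have no pointer or point below $v$. Let $R$ be the shortest prefix with $\PC_t(R)\ge\kappa w_v$, or the whole list if there is none. Execute an optimal solution for $R$. Every other listed request now points to $v$, and this service becomes its witness.
\end{itemize}
One request increases $\PC_t$ by at most $2\tau w_v$, so the service costs $O(w_v)$. Afterwards, every live request below $v$ points above $v$. Pointers never move down.

In step $t$, while some live request $q$ has deadline $t$, let $u$ be the highest empty node above $x_q$, and apply one of two rules.
\begin{enumerate}
\item If $q$ points to a node $v$ above $u$, then \emph{certify} its witness and call \textsc{Service}$(v^+)$.
\item Otherwise, if $z_u+\pi_q<w_u$, abandon $q$ and add $\pi_q$ to $z_u$. If $z_u+\pi_q\ge w_u$, reset $z_u$ to $0$ and call \textsc{Service}$(u)$.
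\end{enumerate}
Each iteration removes at least one live request, so the step ends.

\subsubsection{The Cost Analysis}

\begin{claim}\label{cl:primary}
Rule 2 costs $O(V)$ in total.
\end{claim}
\begin{proof}
The resets of $z_u$ divide the run into phases. Let $Q$ be the set of requests to which rule 2 is applied at $u$ in one phase, including the request that ends it. The phase costs $O(\min\{w_u,\pi(Q)\})$. Rule 2 is applied to each request at most once, so the phases in which all of $Q$ is covered cost $O(V)$ together.

In any other phase, take an uncovered $q\in Q$. Claim~\ref{cl:dich} gives $V_u(I_q)\ge w_u$. Since $q$ does not point above $u$, it was released after the step in which the previous phase ended. So these windows are disjoint for different phases of $u$, and these phases also cost $O(V)$.
\end{proof}

Rule 1 pays $O(w_v)$ when it certifies a service $\lambda$ at $v$. After that, $\lambda$ is the witness of no live request, so it is certified only once. It remains to bound the sum of $w_v$ over certified services. Let $t_\lambda$ be the step of $\lambda$, let $R_\lambda$ be its prefix, and let $c_\lambda$ be the step in which it is certified. Since $\lambda$ left a listed request behind, $\PC_{t_\lambda}(R_\lambda)\ge\kappa w_v$.

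\begin{claim}\label{cl:disjoint}
There are intervals $J_\lambda$, disjoint for the certified services at any one node, such that $t_\lambda\in I_q\subseteq J_\lambda$ for all $q\in R_\lambda$.
\end{claim}
\begin{proof}
Let $\mu$ be the previous certified service at $v$, and put $J_\lambda=(c_\mu,c_\lambda]$, with $c_\mu=0$ if there is none. The request that certifies $\lambda$ came after $R_\lambda$ in the list, so all deadlines in $R_\lambda$ are at most $c_\lambda$. Also, $\mu$ was certified before $\lambda$ took place, since afterwards $\mu$ is nobody's witness. The call \textsc{Service}$(v^+)$ in step $c_\mu$ left all live requests below $v$ pointing above $v^+$. Hence $R_\lambda$ was released after that step. Finally, $R_\lambda$ is live in step $t_\lambda$.
\end{proof}

For a certified service $\lambda$ at $v$, define three quantities.
\begin{itemize}
\item $\Pi_\lambda$ is the total penalty of the requests in $R_\lambda$ that are covered or are not served by the optimum.
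\item $L_\lambda$ is the total length of the optimum's moves during $J_\lambda$ that have both ends in $v$ and length at least $w_v/n$.
\item $m_\lambda$ is the number of the optimum's moves during $J_\lambda$ that enter $v$ from outside.
\end{itemize}

\begin{lemma}\label{lem:cert}
With the sum taken over non-root nodes $c$ of $T$ below $v$ such that $w_c\ge w_v/k$,
\[
w_v\le\Pi_\lambda+L_\lambda+2\tau w_vm_\lambda+2\tau\sum_cV_c(J_\lambda).
\]
\end{lemma}
\begin{proof}
We build a solution for $\PC_{t_\lambda}(R_\lambda)$. Pay $\Pi_\lambda$, and let $R'$ be the remaining requests. They are uncovered, and the optimum serves them during $J_\lambda$.

Form the graph on the points of $v$ whose edges are the optimum's moves inside $v$ during $J_\lambda$. Buy a spanning forest of it. The forest has fewer than $n$ edges, so it costs at most $w_v+L_\lambda$. Now trace back the server that visits a point of $R'$. We find that the component of this point contains either the end of a move entering $v$, or the position of a server at the start of $J_\lambda$. Connect each component of the first kind to a point of $S_{t_\lambda}$ in $v^+$. This costs at most $2\tau w_vm_\lambda$.

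At most $k$ components that meet $R'$ remain. Choose one request of $R'$ in each. Let $U$ be the set of nodes above the chosen requests that are empty in step $t_\lambda$. They all lie below $v$. For each $c\in U$, join the representative of $c$ to that of $c^+$ if $c^+\in U$, and otherwise to a point of $S_{t_\lambda}$ in $c^+$. This completes the solution, and costs at most $2\tau\sum_{c\in U}w_c$.

The nodes of $U$ with $w_c<w_v/k$ lie on at most $k$ paths, so their weights total at most $2w_v$. For every other $c\in U$, Claims~\ref{cl:dich} and~\ref{cl:disjoint} give $w_c\le V_c(J_\lambda)$. Altogether, the solution costs at most $(4\tau+1)w_v$ plus the right-hand side of the lemma. It also costs at least $(4\tau+2)w_v$.
\end{proof}

We sum Lemma~\ref{lem:cert} over all certified services, using Claim~\ref{cl:disjoint}.
\begin{itemize}
\item The sets $R_\lambda$ are disjoint, so $\sum_\lambda\Pi_\lambda\le V+\opt$.
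\item A move of length $\ell$ counts in $L_\lambda$ only at nodes that contain it and have $\ell/2<w_v\le n\ell$. There are $O(\log n)$ such nodes, so $\sum_\lambda L_\lambda=O(\log n)\cdot\opt$.
\item Entering $v$ crosses the edge above $v$, so $\sum_\lambda w_vm_\lambda\le\opt_T$.
\item A node $c$ has $O(\log k)$ ancestors with $w_v\le kw_c$, so the last terms total $O(\log k)\cdot V$.
\end{itemize}
With Claim~\ref{cl:primary}, this proves Theorem~\ref{thm:convert}(b).

\section{Solving the Occupancy Relaxation}\label{sec:solve}

\begin{theorem}\label{thm:occ}
The occupancy problem has a randomized online algorithm with the following ratio against the best sequence of leaf placements with $k'$ servers:
\begin{itemize}
\item[(a)] $O(h\log\frac{2k}{k-k'+1})$, if $T$ has spine depth $h$;
\item[(b)] $O(\log k)$, for any $T$ and $k'=k$.
\end{itemize}
\end{theorem}

Part (b) will follow from~\cite{OAI26}. Our proof of part (a) is a simplified variant of their method. The posterior probabilities, their superadditive combinations and the rule that gives one child the remainder all appear there.

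\subsection{Reduction to a Known Input Distribution}

A \emph{fractional placement} $y$ satisfies the constraints of a placement with real values, and pays $\gamma_v(t)(1-y_v(t))_+$ for a charge. Write $\Delta y_v=y_v(t)-y_v(t-1)$ and $\mov(y)=\sum_{t}\sum_{v\ne\rm root}w_v|\Delta y_v|$. The next lemma is a form of the balanced rounding of~\cite{BBMN15,OAI26}. It is proved in Appendix~\ref{sec:round}.

\begin{lemma}[Rounding]\label{lem:round}
Fractional placements $y(t)$ with $y(0)$ integral can be rounded online to random placements $N(t)$ with $\Pr[N_v(t)=0]=(1-y_v(t))_+$ and $\E\,\mov(N)\le10\,\mov(y)$.
\end{lemma}

A \emph{hidden trajectory} is a finite random sequence $X(t)$ of leaf placements, on a finite probability space with a filtration $(\F_t)$. The start $X(0)$ is fixed, but $X$ need not be adapted. Put $u_v(t)=\Pr[X_v(t)=0\mid\F_t]$. An adapted sequence of fractional placements \emph{$\rho$-tracks} $X$ if
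\[
(1-y_v(t))_+\le\rho\,u_v(t)\ \text{ for all }v,t,\qquad\text{and}\qquad\E\,\mov(y)\le\rho\,\E\,\mov(X)+b,
\]
where $b$ depends only on $T$ and $k$.

\begin{lemma}\label{lem:minimax}
If every hidden trajectory can be $\rho$-tracked, then the occupancy problem has an $O(\rho)$-competitive randomized algorithm.
\end{lemma}
\begin{proof}
A fractional algorithm assigns a fractional placement to every input prefix. These algorithms form a product of compact convex sets, and the cost on a fixed input is convex and continuous. Define the \emph{excess} on an input as this cost minus $\rho$ times the optimal cost of leaf placements.

Take a distribution on finitely many inputs, padded with zero charges to a common length. Let $X$ be an optimal solution of the random input, and let $\F_t$ be generated by the charges up to step $t$. The charge $\gamma_v(t)$ is $\F_t$-measurable, so
\[
\E[\gamma_v(t)u_v(t)]=\E\big[\gamma_v(t)\one[X_v(t)=0]\big].
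\]
Hence a tracker of $X$ has expected excess at most $b'=b+k\sum_vw_v$, where the last term pays for its starting position. By the minimax theorem, one algorithm has excess at most $b'$ on each of the finitely many inputs. By compactness, one algorithm has excess at most $b'$ on all inputs. Now apply Lemma~\ref{lem:round}.
\end{proof}

\subsection{Tracking for Small Spine Depth}

We first follow a single posterior probability with few updates.

\begin{lemma}\label{lem:lazy}
Let $Z(t)\in\{0,1\}$ be random, with $Z(0)$ fixed. Let $z(t)=\E[Z(t)\mid\F_t]$ and $\delta,\eta\in(0,1]$. There is an adapted $\hat z(t)$, always within a factor $e^{\eta}$ of $z(t)+\delta$, with
\[
\E\sum_t|\Delta\hat z|\le\frac4\eta\ln\Big(1+\frac1\delta\Big)\,\E\sum_t|\Delta Z|.
\]
\end{lemma}
\begin{proof}
Start with $\hat z=Z(0)+\delta$, and reset $\hat z$ to $z(t)+\delta$ whenever the required factor would be violated. Let $D(p,a)=p\ln(p/a)-p+a=\int_a^p\ln(s/a)\,ds\ge0$. We use the potential $D(Z+\delta,\hat z)$, which starts at $0$.

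In each step, first change $Z$. This raises the potential by at most $\ln(1+1/\delta)|\Delta Z|$. Then consider a reset from $a$ to $a'=z(t)+\delta$. The difference $D(p,a')-D(p,a)$ is affine in $p$, so the expected change given $\F_t$ is $-D(a',a)$. If $a'>e^\eta a$, concavity of the integrand gives $D(a',a)\ge\eta(a'-a)/2$. If $a'<e^{-\eta}a$, then $D(a',a)\ge(a-a')^2/(2a)\ge\eta(a-a')/4$. Summing over the steps proves the lemma.
\end{proof}

Set $\eta=\frac1{2h}$, and define $\delta$ by $5\delta=\frac{k-k'+1/2}{2k+1}\le\frac12$. Fix a step $t$. For $\beta\in[1,5]$ and a random variable $Y\in\{0,\dots,k'\}$, let
\[
g_\beta(Y)=\sum_{j=1}^{k'}\big(1-\beta(\Pr[Y<j\mid\F_t]+\delta)\big)_+ .
\]
This quantity is non-increasing in $\beta$.

\begin{claim}\label{cl:super}
$g_\beta(X_v)\ge\sum_{c:\,c^+=v}g_\beta(X_c)$ for every internal node $v$.
\end{claim}
\begin{proof}
Work conditionally on $\F_t$, and put $\theta=1/\beta-\delta\in(0,1]$. If $0\le\xi\le1$ and $\E\xi=\theta$, then $\E[\xi\one[Y\ge j]]\ge(\theta-\Pr[Y<j])_+$. Equality holds for all $j$ when $\xi$ is concentrated on the lowest values of $Y$. Thus $g_\beta(Y)=\beta\min_\xi\E[\xi Y]$. A minimum of linear functions is superadditive, and $X_v=\sum_cX_c$.
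\end{proof}

Let $\hat z_{v,j}$ be given by Lemma~\ref{lem:lazy} for $Z=\one[X_v<j]$, and let $\beta_v=e^{2\eta H(v)}\in[1,e]$. Define $f_{\rm root}=k'$, and
\[
f_c=\sum_{j=1}^{k'}(1-\beta_c\hat z_{c,j})_+\quad\text{for every head }c.
\]
The spine child of $v$ receives $f_v$ minus the values of the other children of $v$.

\begin{claim}\label{cl:inv}
$f_v\ge g_{\beta_ve^\eta}(X_v)\ge0$ for every node $v$.
\end{claim}
\begin{proof}
For the root this is clear, and for a head it follows from the accuracy of $\hat z$. Let $s$ be the spine child of a node $v$ that satisfies the claim, and put $\beta=\beta_ve^\eta=\beta_se^\eta$. Every other child $c$ has $f_c\le g_{\beta_ce^{-\eta}}(X_c)=g_\beta(X_c)$. Claim~\ref{cl:super} now gives $f_s\ge g_\beta(X_s)$.
\end{proof}

In particular, $f_v\ge1-5(u_v+\delta)$. To bound the movement, note that
\[
\sum_{c:\,c^+=v}|\Delta f_c|\le|\Delta f_v|+2\sum_{\text{heads }c:\,c^+=v}|\Delta f_c|.
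\]
Multiply by $w_v/\tau\le w_v/2$ and sum over $v$. It follows that $\mov(f)$ is at most four times the movement of the heads. Since $\sum_j|\Delta\one[X_c<j]|=|\Delta X_c|$, Lemma~\ref{lem:lazy} gives
\[
\E\,\mov(f)\le O\big(h\ln(1+1/\delta)\big)\,\E\,\mov(X)=O\Big(h\log\frac{2k}{k-k'+1}\Big)\,\E\,\mov(X).
\]

It remains to remove the additive term $\delta$. Let $f'=f/(1-5\delta)$. Then $f'_v\ge1-10u_v$ and $f'_{\rm root}\le k+\frac12$. As in~\cite{BCLLM18}, apply the map $\sigma(x)=\max_{j\in\mathbb Z_{\ge0}}\min\{j,2x-j\}$. It is non-negative, monotone, superadditive and $2$-Lipschitz. It also satisfies $\sigma(k+\frac12)=k$ and $(1-\sigma(x))_+\le2(1-x)_+$.

Put $y_v=\sigma(f'_v)$ for non-root nodes, and $y_{\rm root}=k$. This is a fractional placement with $(1-y_v)_+\le20u_v$ and $\mov(y)\le4\,\mov(f)$. Lemma~\ref{lem:minimax} now proves Theorem~\ref{thm:occ}(a).

\subsection{Tracking in the General Case}

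\begin{lemma}[{\cite[Section 3]{OAI26}}]\label{lem:oai}
The following holds if $\tau$ is a sufficiently large constant. Let $X$ be a hidden trajectory of $k$ servers such that, in each step $t$, some leaf determined by $\F_t$ surely holds a server. Then there are adapted fractional placements $y(t)$ with
\[
\E\,\mov(y)\le O(\log k)\,\E\,\mov(X)+b\qquad\text{and}\qquad y_v(t)\ge1-4u_v(t)\ \text{ for all }v,t,
\]
where $b$ depends only on $T$ and $k$.
\end{lemma}

The movement bound is the ``Dominated tree allocation'' theorem of~\cite{OAI26}, whose lengths agree with ours up to constants. The second inequality is not in the statement of that theorem. It follows from the invariant that their allocation maintains, namely
\[
y_v\ge\sum_{j}l^{\beta_v}\big(\Pr[X_v<j\mid\F_t]\big).
\]
There $3\le\beta_v\le3.01$, and $l^\beta$ is non-negative, convex, and equal to $1-\beta p$ near $p=0$. So the term $j=1$ alone is at least $1-4u_v$.

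Given any hidden trajectory, attach a new path from the root to a new leaf, and keep one extra hidden server there. Lemma~\ref{lem:oai}, applied with $k+1$ servers, puts at least one unit on the new path. Deleting that path leaves an $O(\log k)$-tracker with $k$ servers. Lemma~\ref{lem:minimax} then proves Theorem~\ref{thm:occ}(b).

\section{Extension to Delays}\label{sec:delay}

We use the reduction of~\cite{GKP20}. Given a request $(x,a,F)$, we may assume $F(a)=0$. For each $t$ with $F(t+1)>F(t)$, release a request at $x$ with window $[a,t]$ and penalty $F(t+1)-F(t)$. A solution that first visits $x$ in step $t'\ge a$ pays penalties totalling exactly $F(t')$. So it suffices to prove the theorems for \STWP.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Build an HST whose nodes of level $\ell$ are the components left by deleting all edges longer than $\tau^{\ell-1}/h$ from the given tree. The levels run from one where all components are single vertices to one where there is a single component. The spine child of a component is the child containing its top vertex. Passing to a head moves the top vertex strictly down, so the spine depth is $h$.

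Suppose the longest edge on the path between $x\ne y$ has length $m$. Their lowest common ancestor has the least level $\ell$ with $\tau^{\ell-1}\ge hm$. Hence
\[
d(x,y)\le2hm\le2\tau^{\ell-1}\le d_T(x,y)\le4\tau^{\ell-1}\le4\tau h\,d(x,y).
\]
So $\opt_T=O(h)\cdot\opt$. Run an algorithm of Theorem~\ref{thm:occ}, of ratio $\rho$, on the charges of Section~\ref{sec:relax}. These do not depend on its random choices, so $\E V\le2\rho\,\opt_T+b$ by Claim~\ref{cl:valid}. Theorem~\ref{thm:convert}(a) gives the ratio $O(h^2\rho)$. The two parts of Theorem~\ref{thm:occ} give the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For constant $\tau$, there is a finitely supported distribution on HSTs with $d\le d_T$ and $\E\,d_T\le O(\log n)\,d$ for every pair of points~\cite{FRT04}. Draw $T$ from it. By Claim~\ref{cl:valid} and Theorems~\ref{thm:occ}(b) and~\ref{thm:convert}(b), the expected cost is at most
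\[
O(\log^2k)\cdot\E\,\opt_T+O(\log n)\cdot\opt
\]
plus a constant. Here $\E\,\opt_T=O(\log n)\cdot\opt$. For an ultrametric, a single HST has $\opt_T=O(\opt)$.
\end{proof}

To avoid Lemma~\ref{lem:oai}, mark a child with the most leaves at every node. The spine depth is then $O(\log n)$, and Theorem~\ref{thm:occ}(a) can replace part (b).

\begin{thebibliography}{99}\small
\bibitem{ACKPZ26} S.~Ahmadian, S.~Chawla, R.~Kumar, M.~Purohit, S.~Zhang. Multi-level aggregation via dual fitting: an $O(D)$-competitive algorithm. arXiv:2608.04258, 2026.
\bibitem{ACKT20} Y.~Azar, A.~Chiplunkar, S.~Kutten, N.~Touitou. Set cover with delay -- clairvoyance is not required. ESA 2020.
\bibitem{AGGP17} Y.~Azar, A.~Ganesh, R.~Ge, D.~Panigrahi. Online service with delay. STOC 2017.
\bibitem{AT19} Y.~Azar, N.~Touitou. General framework for metric optimization problems with delay or with deadlines. FOCS 2019.
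\bibitem{AT20} Y.~Azar, N.~Touitou. Beyond tree embeddings -- a deterministic framework for network design with deadlines or delay. FOCS 2020.
\bibitem{BBMN15} N.~Bansal, N.~Buchbinder, A.~Madry, J.~Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. J.~ACM, 2015.
\bibitem{BBN12} N.~Bansal, N.~Buchbinder, J.~Naor. A primal-dual randomized algorithm for weighted paging. J.~ACM, 2012.
\bibitem{BDT26} J.~Born, Y.~Disser, L.~Thelen. Tight weighted paging with delay via mirror descent. arXiv:2610.24655, 2026.
\bibitem{BCR23} S.~Bubeck, C.~Coester, Y.~Rabani. The randomized $k$-server conjecture is false! STOC 2023.
\bibitem{BCLLM18} S.~Bubeck, M.~B.~Cohen, Y.~T.~Lee, J.~R.~Lee, A.~Madry. $k$-server via multiscale entropic regularization. STOC 2018.
\bibitem{FRT04} J.~Fakcharoenphol, S.~Rao, K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. J.~Comput.\ Syst.\ Sci., 2004.
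\bibitem{GKP20} A.~Gupta, A.~Kumar, D.~Panigrahi. Caching with time windows and delays. arXiv:2006.09665, 2020; SIAM J.~Comput., 2022.
\bibitem{GKP21} A.~Gupta, A.~Kumar, D.~Panigrahi. A hitting set relaxation for $k$-server and an extension to time-windows. FOCS 2021.
\bibitem{IW91} M.~Imase, B.~M.~Waxman. Dynamic Steiner tree problem. SIAM J.~Discrete Math., 1991.
\bibitem{NT26} J.~Naor, T.~Tsachor. Tight bounds for paging with delay and joint replenishment with varying opening costs. arXiv:2610.30430, 2026.
\bibitem{OAI26} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, September 2026.
\bibitem{Tou23} N.~Touitou. Improved and deterministic online service with deadlines or delay. STOC 2023.
\bibitem{You91} N.~Young. On-line caching as cache size varies. SODA 1991.
\end{thebibliography}

\appendix
\section{A Lower Bound for \STW}\label{sec:lower}

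We prove Theorem~\ref{thm:lower}, first for $k=1$. Put $\varepsilon=1/\sqrt L$.

\paragraph{The Graph.}
Let $G_0$ be an edge of length $1$ between $s$ and $s'$. Obtain $G_j$ from $G_{j-1}$ by replacing every edge with a \emph{diamond}: two parallel paths, called sides $0$ and $1$, each with two edges of length $2^{-j}$. This preserves the existing distances. The $n_j=4^j/2$ new vertices have \emph{level} $j$. They are pairwise non-adjacent in $G_j$, so their distances are at least $2^{1-j}$.

Call the edges of $G_L$ \emph{core} edges. To each vertex of level $j$, attach a \emph{leaf of level $j$} by a pendant edge of length $\varepsilon2^{-j}$. The resulting graph is planar and has $O(4^L)$ vertices. We view moves as walks in it.

\paragraph{The Requests.}
The input is a concatenation of independent \emph{blocks}. A block has rounds $1,\dots,2^L$. For each $j\in\{1,\dots,L\}$, these are divided into consecutive \emph{$j$-epochs} of $2^j$ rounds. Let $B=2^{L+2}$. A clock gives the current step, and it shows a multiple of $B^L$ at the start of the block. Each round proceeds as follows.
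\begin{enumerate}
\item Advance the clock by one. For every $j$ such that a $j$-epoch begins in this round, release a request at each leaf of level $j$. Its deadline is the next multiple of $B^j$.
\item For every $j$ such that a $j$-epoch ends in this round, in increasing order, toss an independent coin. With probability $\varepsilon$, \emph{level $j$ fires}: the clock jumps to the next multiple of $B^j$, and nothing is released during the jump.
\end{enumerate}
After the last round, the clock is advanced to the first multiple of $B^L$ that is at least its value.

A block has fewer than $2^{L+1}$ unit advances and firings. Apart from firings of level at least $j$, each of them advances the clock by at most $B^{j-1}$. Hence a deadline of level $j$ is reached only when some level $j'\ge j$ fires, or when the block ends.

\begin{claim}
Each block has an offline solution that starts and ends at $s$ and has expected cost at most $5\cdot2^L$.
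\end{claim}
\begin{proof}
In round $i$ the server walks from $s$ to $s'$ or back, at cost $1$. In every diamond of level $j$, it takes the side given by the $j$th lowest bit of $i-1$. The lowest $j$ bits take all values during a $j$-epoch, so the server passes every vertex of level $j$ in each $j$-epoch.

Call a $j$-epoch \emph{final} if it is the last one, or if some level $j'\ge j$ fires at its end. In a final $j$-epoch the server also visits all leaves of level $j$, at extra cost $2n_j\varepsilon2^{-j}=\varepsilon2^j$. Every request of level $j$ is then served in time, in the first final $j$-epoch that starts at or after its release.

The expected number of final $j$-epochs is at most $1+\sum_{j'\ge j}\varepsilon2^{L-j'}\le1+2\varepsilon2^{L-j}$. So the expected cost is at most
\[
2^L+\sum_{j=1}^L\big(\varepsilon2^j+2\varepsilon^22^L\big)\le2^L(1+2\varepsilon+2)\le5\cdot2^L.\qedhere
\]
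\end{proof}

\begin{claim}\label{cl:lb}
From any starting point, every deterministic online algorithm has expected cost at least $\frac38(L-1)\varepsilon2^L$ on a block.
\end{claim}
\begin{proof}
Fix $j\ge2$ and a $j$-epoch. Consider the steps from its start up to the clock value at which its level-$j$ coin is tossed. Suppose the algorithm visits $m$ leaves of level $j$ during these steps. The number $m$ is independent of that coin. The algorithm pays at least $(m-1)\varepsilon2^{-j}$ on pendant edges of level $j$ during these steps.

If level $j$ fires, the algorithm must visit the other $n_j-m$ leaves during the jump. This costs at least $(n_j-m-1)_+2^{1-j}$ on core edges. Given $m$, the expected sum of the two costs is at least
\[
\varepsilon2^{-j}\big(m-1+2(n_j-m-1)_+\big)\ge\varepsilon2^{-j}(n_j-2)\ge\tfrac38\varepsilon2^j.
\]

No cost is counted twice. Pendant edges of different levels are distinct, different $j$-epochs use disjoint steps, and core edges are counted only during jumps, which are disjoint. Summing over the $2^{L-j}$ epochs of each level $j\ge2$ proves the claim.
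\end{proof}

The ratio of the two bounds is $\Omega(\sqrt L)$. Using many blocks makes any additive constant negligible, and Yao's principle proves the theorem for $k=1$.

For $k>1$, attach $k-1$ new vertices to $s$ by edges of length $\Gamma$. Request each of them in every step, with that step as its window. Choose $\Gamma$ larger than the cost of serving all requests of any block upon release with one server. The offline solution parks a server on each new vertex.

Until a $k$-server algorithm crosses a long edge in a block, it has only one server in the old graph. A one-server algorithm can imitate it until then, and serve everything immediately afterwards. This costs no more than the $k$-server algorithm pays in the block, so Claim~\ref{cl:lb} still applies. This completes the proof of Theorem~\ref{thm:lower}.

The same input gives an $\Omega(\sqrt{\log n})$ bound for edge-weighted Steiner tree with deadlines, rooted at $s$. The offline solution buys the edges of its walks. During a jump, each remaining leaf of level $j$ forces the algorithm to buy core length $2^{-j}$ within distance $2^{-j}$ of the leaf's neighbor, and these neighborhoods share no edges.

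\section{Proof of the Rounding Lemma}\label{sec:round}

Give each internal node an extra child that holds its mass not assigned to its children. Call a random integer \emph{balanced for} $y$ if it has mean $y$ and takes values in $\{\lfloor y\rfloor,\lceil y\rceil\}$. We keep every $N_v$ balanced for $y_v$, which gives $\Pr[N_v=0]=(1-y_v)_+$. The random choices made so far always form a finite probability space, determined by the input so far.

\begin{claim}\label{cl:local}
Let $(N_c)$ be balanced for $(y_c)$ coordinatewise, with sum $S$. Let $S'$ be balanced for $\sum_cy'_c$, on the same space. Using extra randomness, we can choose $(N'_c)$ balanced for $(y'_c)$, with sum $S'$ and
\[
\E\|N'-N\|_1\le\E|S'-S|+2\|y'-y\|_1 .
\]
\end{claim}
\begin{proof}
Call a random real vector $Z$ \emph{admissible} if $\E Z=y'$ and $Z_c\in[\lfloor y'_c\rfloor,\lceil y'_c\rceil]$ for all $c$. Put $r(Z)=\sum_cZ_c-S'$, so that $\E\,r(Z)=0$.

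For each $c$, shift $N_c$ by a constant in the direction of $y'_c-y_c$, and clip the result to $[\lfloor y'_c\rfloor,\lceil y'_c\rceil]$. By continuity, some shift gives mean $y'_c$, and all outcomes move in the same direction. This yields an admissible $Z^0$ with $\E\|Z^0-N\|_1=\|y'-y\|_1$. Hence $\E|r(Z^0)|\le\E|S'-S|+\|y'-y\|_1$.

Among admissible $Z$ with $\E\|Z-Z^0\|_1+\E|r(Z)|\le\E|r(Z^0)|$, choose one minimizing $\E|r(Z)|$. We claim that $r(Z)=0$. Otherwise there are outcomes $\omega,\omega'$ with $r>0$ at $\omega$ and $r<0$ at $\omega'$. Let $A=\{c:Z_c(\omega)>\lfloor y'_c\rfloor\}$. If $Z_c(\omega')=\lceil y'_c\rceil$ for all $c\in A$, then
\[
S'(\omega)<\sum_c\lfloor y'_c\rfloor+|A|<S'(\omega'),
\]
which is impossible because $S'$ is balanced. So some $c\in A$ has $Z_c(\omega')<\lceil y'_c\rceil$. For a small $\zeta>0$, decrease $Z_c(\omega)$ by $\zeta/\Pr[\omega]$ and increase $Z_c(\omega')$ by $\zeta/\Pr[\omega']$. This keeps $Z$ admissible, lowers $\E|r(Z)|$ by $2\zeta$, and raises $\E\|Z-Z^0\|_1$ by at most $2\zeta$. That contradicts minimality.

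The vectors in our box with a given integer sum form an integral polytope. So in each outcome we can round $Z$ to a random integer vector $N'$ in the box, with the same sum and with mean $Z$. The function $|\cdot-N_c|$ is affine between consecutive integers. Thus $\E\|N'-N\|_1=\E\|Z-N\|_1\le\E|r(Z^0)|+\|y'-y\|_1$.
\end{proof}

In each step, apply Claim~\ref{cl:local} to the children of every node, from the root downwards. The change in the extra child of $v$ is at most $|\Delta y_v|+\sum_c|\Delta y_c|$, where $c$ ranges over the original children. Therefore
\[
\E\sum_c|\Delta N_c|\le\E|\Delta N_v|+2|\Delta y_v|+4\sum_c|\Delta y_c|.
\]
Multiply by $w_v/\tau\le w_v/2$, and sum over all nodes and steps. The root never changes, so $\E\,\mov(N)\le\frac12\E\,\mov(N)+5\,\mov(y)$. This proves Lemma~\ref{lem:round}.

\end{document}
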